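\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Hom{\mathrm{Hom}}
\def\PSPACE{\mathrm{PSPACE}}
\def\pH{{}^{p}H}
\def\pD{{}^{p}D}
\newcommand{\lie}[1]{\mathfrak{#1}}

\title[Complexity of socle filtrations and of Khovanov homology]
{The complexity of the socle filtrations of principal series
representations and of Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E46; Secondary 57K18, 68Q17}
\keywords{principal series representation, socle filtration,
discrete series, Khovanov homology, polynomial space}

\begin{document}

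\begin{abstract}
We study the socles of the principal series modules induced from minimal
parabolic subgroups. To every finite graph we attach a discrete series
module of a real symplectic group and a principal series module, and we
describe the embeddings of the first into the second by the independent
sets of the graph. It follows that deciding whether a given discrete
series lies in the socle of a given principal series is PSPACE-hard.
Similar results hold for $U(n,n)$, $SL(n,\R)$ and $GL(n,\C)$. Thus the
composition series problem has no solution of Kazhdan--Lusztig type,
unless the counting hierarchy equals PSPACE. We find the same linear
algebra in the complexes of tangles, and prove that Khovanov homology is
PSPACE-complete.
\end{abstract}

\maketitle

\section{Introduction}

The composition factors of a principal series module of a real reductive
group are computed by the Kazhdan--Lusztig--Vogan polynomials
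(\cite{KL}, \cite{V}). The way in which these factors are put together
is recorded by the socle filtration. Its first floor is the largest
semisimple submodule, its second floor is the socle of the quotient by the
first, and so on. To determine it is the composition series problem.

For a standard module with its Langlands submodule at the bottom, the
socle filtration is the weight filtration, so the same polynomials give
the answer (\cite[\S5]{BB93}). Weight filtrations of other induced modules
are studied in \cite{CC}. Much less is known about their socle
filtrations. Collingwood \cite{C} treated real rank one, where an
irreducible module with regular infinitesimal character has at most three
embeddings into principal series. Hashimoto, Taniguchi and Yamanaka
\cite{HTY} determined the filtrations for $SL(3,\R)$ and $Sp(2,\R)$, and
offered their tables as a step towards a general solution. For complex
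groups, Abe \cite{A} decided when there is a nonzero map between two
principal series, and related socles are computed in \cite{KMM}. The first
floor is already a classical problem, since it asks for all the embeddings
in Casselman's subrepresentation theorem. For discrete series this was
studied by Knapp and Wallach \cite{KW}, Matsuki and Oshima \cite{MO} and
Yamashita \cite{Y}.

Our purpose is to show that the general problem is of a different nature
from the problem of composition factors. All our modules have the trivial
infinitesimal character, and $Sp(n,\R)$ has rank $n$. We prove the
following.
\begin{enumerate}
\item For every graph there are a discrete series module and a principal
series module, of $Sp(2n,\R)$ and also of $U(n,n)$, whose space of
embeddings is described by sliding tokens on the graph
(Theorem~\ref{thm:formula}). The multiplicity of a discrete series in the
socle can be exponential in $n$.
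\item It is $\PSPACE$-hard to decide whether a given discrete series of
these groups is a submodule of a given principal series. The same holds
for unitary irreducible modules of $SL(2n,\R)$ and $GL(n,\C)$
(Theorem~\ref{thm:hard}).
\item Kazhdan--Lusztig polynomials are signed counts of combinatorial
objects. No formula built from such counts gives the socle, unless the
counting hierarchy equals $\PSPACE$ (Corollary~\ref{cor:noformula}).
\item It is $\PSPACE$-complete to decide whether the Khovanov homology of
a link is nonzero on a given diagonal $i-j=k$ (Theorem~\ref{thm:Kh}).
\end{enumerate}
Statement (3) depends on the complexity hypothesis in it, and the other
three are unconditional. We prove no upper bound for the complexity of
general socle filtrations.

The last result comes from the fact that principal series of $GL(n,\C)$
correspond to braids, and spaces of maps to link homology (\cite{Kh2},
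\cite{WW}). Khovanov homology \cite{Kh} is $\#\mathrm{P}$-hard because the
Jones polynomial is (\cite{JVW}); see \cite{SRZLL} and \cite{KS} for
recent work on its complexity. As far as we know, no stronger lower bound
was available.

We use several ideas from elsewhere. Lemma~\ref{lem:delete} is a form of
the Markov move in \cite{Kh2}. Hearn and Demaine \cite{HD} showed that
sliding tokens can simulate polynomial space. The homology of succinctly
given simplicial complexes was shown to be hard in \cite{CK} and
\cite{Ru}. The use of twists as projectors is due to Rozansky \cite{Ro},
and the diagonal grading is the one in \cite{Ng}.

The paper is arranged as follows. Section~\ref{sec:cells} expresses
embeddings by the cohomology of varieties, and Section~\ref{sec:outline}
outlines the computation. Section~\ref{sec:graph} contains the linear
algebra attached to a graph, and Section~\ref{sec:tools} the tools from
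the convolution category. Two computations in Section~\ref{sec:small} lead
to the multiplicity formula in Section~\ref{sec:mult}. We determine its
consequences for principal series in Section~\ref{sec:hard}, and treat
Khovanov homology in Section~\ref{sec:Kh}.

We end with some notation. As in \cite{HTY}, $K$ is a maximal compact
subgroup of $G$, $P_m=M_mA_mN_m$ is a minimal parabolic subgroup, and
$I(\sigma,\nu)$ is the normalized principal series $(\lie g,K)$-module.
German letters denote complexified Lie algebras. Coefficients are complex,
and $\Hom^j(X,Y)$ means $\Hom(X,Y[j])$.

\section{Embeddings and Bruhat cells}\label{sec:cells}

Let $G$ be one of $GL(n,\C)$, $U(n,n)$, $SL(2n,\R)$, $Sp(2n,\R)$. These
groups are quasi-split, so $\lie b=\lie m_m+\lie a_m+\lie n_m$ is a Borel
subalgebra. It is the base point of the flag variety $\mathcal B$ of
$\lie g$. Let $C_w\subset\mathcal B$ be the Bruhat cell of an element $w$
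of the Weyl group of $\lie g$, and let $\rho$ be half the sum of the
positive roots. The sum of roots $\rho-w\rho$ defines a character of
$M_mA_m$. Put
\[
I_w:=I\bigl(e^{\rho-w\rho}|_{M_m},\,-w\rho|_{\lie a_m}\bigr).
\]
This module has the trivial infinitesimal character.

Let $Q\subset\mathcal B$ be the inverse image of a closed $K_\C$-orbit in
a partial flag variety. Under localization, the perverse sheaf
$\C_Q[\dim Q]$ corresponds to an irreducible module $V(Q)$. In our
examples it is a unitary module $A_{\lie q}(0)$ (\cite{HMSW}, \cite{VU}).
If $G$ has a compact Cartan subgroup and $Q$ is a closed orbit, it is a
discrete series module.

\begin{proposition}\label{prop:cells}
Put $d=\dim Q+\ell(w)-\dim\mathcal B$. Then $Q\cap C_w$ is empty or smooth
of pure dimension $d$, and
\[
\Hom_{\lie g,K}(V(Q),I_w)^*\simeq H^d(Q\cap C_w)^{M_m}.
\]
\end{proposition}

\begin{proof}
Write $V=V(Q)$. By Casselman's Frobenius reciprocity (\cite[\S4]{HS}), the
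left side is the $e^{\rho-w\rho}$-isotypic part of $H_0(\lie n_m,V)$. The
weight spaces of $H_*(\lie n_m,V)$ are the fibres at the base point of the
derived localizations of $V$. By Beilinson and Bernstein \cite{BB83}, the
localization twisted by $w$ arises from the dominant one by integration
over the flags in relative position $w$, up to a homogeneous line bundle.
If $\mathcal V$ is the perverse sheaf of $V$ and
$j\colon C_w\to\mathcal B$ is the inclusion, this gives an isomorphism of
$M_m$-modules
\[
H_p(\lie n_m,V)_{\rho-w\rho}\simeq
H^{-p}\bigl(C_w,\,j^!\mathcal V[\operatorname{codim}C_w]\bigr)
\otimes e^{\rho-w\rho}.
\]
The last factor does not depend on $V$, and is fixed by Kostant's theorem
for the trivial module. Since $\lie k+\lie b=\lie g$, the varieties $Q$
and $C_w$ are transversal. Hence the complex on the right is
$\C_{Q\cap C_w}[d]$.
\end{proof}

\section{Outline of the argument}\label{sec:outline}

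The category of Harish-Chandra modules of $SL(2,\C)$ with the trivial
infinitesimal character is the module category of a four-dimensional
algebra $R$. We take one copy of $R$ for each end of each edge of a graph.
Grouping the copies by edges gives a module $X$, and grouping them by
vertices gives a module $Y$. We first show that $\Hom(X,Y)$ is a space of
functions on independent sets.

Next we realize $X$ as a restriction of an irreducible module of
$GL(n,\C)$, and $Y$ as a restriction of a principal series. A formula of
Mackey type identifies $\Hom(X,Y)$ with a space of embeddings. This space
is dual to the top cohomology of a variety, and we find the same variety
in the flag varieties of the three other groups. Finally we choose the
graph so that its tokens run a given computation. For links, only the
realization of $X$ and $Y$ has to be changed.

\section{The modules attached to a graph}\label{sec:graph}

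\subsection{The algebra $R$}
Let $R$ be the algebra of the quiver with two vertices, two opposite
arrows $a,b$, and the relations $ab=ba=0$. It has four indecomposable
modules, which we call \emph{elementary}. Two are simple: $L$ at the
source of $a$, and $\delta$ at its target. The module $\Delta$ has head
$L$ and socle $\delta$, and $\nabla$ has head $\delta$ and socle $L$.
These two are projective and injective. An $R$-module is determined by the
dimensions of the spaces of maps to it from the elementary modules.

Let $H$ be a finite set, whose elements we call \emph{legs}. An
$R^{\otimes H}$-module $Y$ consists of spaces $Y_S$ for $S\subset H$ and
maps
\[
a_h\colon Y_S\to Y_{S\cup h},\qquad b_h\colon Y_{S\cup h}\to Y_S
\qquad(h\notin S).
\]
They satisfy $a_hb_h=b_ha_h=0$, and maps for different legs commute. The
$R$-module formed by $Y_S$ and $Y_{S\cup h}$ is the \emph{slice} at
$(h,S)$. Let $P_S$ be the tensor product over the legs other than $h$,
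with the factor $\nabla$ on $S$ and $\Delta$ elsewhere. For an $R$-module
$Z$ placed on the leg $h$,
\begin{equation}\label{eq:slice}
\Hom(Z\boxtimes P_S,Y)=\Hom_R(Z,\text{slice of $Y$ at }(h,S)).
\end{equation}
The dual formula, for maps out of $Y$, has $\Delta$ on $S$ and $\nabla$
elsewhere.

\begin{definition}
Let $\Pi$ be a partition of $H$ into blocks. We call $Y$ a
\emph{$\Pi$-module} if its slice at $(h,S)$ is $\Delta$ whenever $S$ meets
the block of $h$, and is $\nabla$ otherwise. If there is only one block,
we call $Y$ a \emph{star}.
\end{definition}

\begin{lemma}\label{lem:normal}
A $\Pi$-module is a tensor product of stars. It has a basis $y_S$, and
there are constants $\lambda_h\ne0$, such that $a_hy_S=y_{S\cup h}$ if $S$
meets the block of $h$, and $b_hy_{S\cup h}=\lambda_hy_S$ if it does not.
The remaining maps are zero.
\end{lemma}

\begin{proof}
For a star, choose $y_H$ and $y_\emptyset$. For $S\neq\emptyset$ define
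$y_S$ by $(\prod_{h\notin S}a_h)y_S=y_H$. The formulas follow from
commutativity, and they show that a star has only scalar endomorphisms.

In general, fix a block $B$. Each subset of $H\setminus B$ determines a
star on $B$. The nonzero maps of the legs outside $B$ are isomorphisms
between these stars, and they connect all of them. Hence $Y$ is the tensor
product of one star with a module on $H\setminus B$. The latter satisfies
the definition for the other blocks, and we use induction.
\end{proof}

\subsection{Sliding tokens}
Let $\Gamma$ be a finite simple graph without isolated vertices, and let
$F$ be a set of vertices, called \emph{pinned}. We regard an independent
set $T$ as a placement of tokens. A \emph{slide} moves one token from $v$
to a neighbour $u$ and must give an independent set $T'$. We call $T$
\emph{good} if it is a maximal independent set and contains $F$.

Suppose given nonzero constants with $\kappa_{v,u}\kappa_{u,v}=1$, one
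pair for each edge. Let $\mathcal S_\kappa(\Gamma,F)$ be the space of
functions $f$ on independent sets such that
\[
f(T)=0\ \text{ unless $T$ is good},\qquad
f(T')=\kappa_{v,u}f(T)\ \text{ for every slide}.
\]
Call a connected component of the graph of slides \emph{stable} if all its
members are good. If every stable component is a tree, then
$\dim\mathcal S_\kappa(\Gamma,F)$ is the number of stable components, for
every $\kappa$.

Let $H$ have one leg for each end of each edge, and one \emph{pin leg} for
each vertex in $F$. Let $\Pi_V$ group the legs by their vertices. Let
$\Pi_E$ group the legs other than the pin legs by their edges.

\begin{proposition}\label{prop:slide}
Let $Y$ be a $\Pi_V$-module. Let $X$ be the tensor product of a
$\Pi_E$-module with a copy of $L$ on each pin leg. Then
$\Hom(X,Y)\simeq\mathcal S_\kappa(\Gamma,F)$ for some $\kappa$.
\end{proposition}

\begin{proof}
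A star on two legs $h,h'$ is generated by $x_h$ and $x_{h'}$, subject to
\[
a_{h'}x_h=a_hx_{h'},\qquad b_hx_h=\lambda\, b_{h'}x_{h'}\quad(\lambda\ne0).
\]
Indeed, these relations generate a submodule of dimension four in a
projective module of dimension eight. The module $L$ has one generator,
killed by $a$. So $X$ has one generator for each choice of one leg of
every edge. We view such a choice as an orientation $o$, each edge
pointing to its chosen end. A homomorphism sends this generator to
$f(o)y_o$ for a number $f(o)$.

Fix an edge $uv$ and orient all the other edges. Let $f_u,f_v$ be the
values of $f$ when this edge points to $u$ or to $v$. Put $\epsilon_u=1$
if another edge points to $u$, and $\epsilon_u=0$ otherwise. By
Lemma~\ref{lem:normal} the relations become
\[
\epsilon_vf_u=\epsilon_uf_v,\qquad
(1-\epsilon_v)f_v=\kappa_{v,u}(1-\epsilon_u)f_u,
\]
where $\kappa_{v,u}\neq0$ depends only on the edge. Thus:
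\begin{enumerate}
\item[(i)] $f_u=f_v$ if $\epsilon_u=\epsilon_v=1$;
\item[(ii)] $f_v=0$ if $\epsilon_u=1$ and $\epsilon_v=0$, and
symmetrically;
\item[(iii)] $f_v=\kappa_{v,u}f_u$ if $\epsilon_u=\epsilon_v=0$.
\end{enumerate}
The pin legs say that $f(o)=0$ if an edge points to a pinned vertex.

Let $T(o)$ be the independent set of vertices to which no edge points.
Suppose that it is not maximal, so that some $v\notin T(o)$ has no
neighbour in $T(o)$. Reverse the edges pointing to $v$ one at a time. By
(i) the value of $f$ is unchanged until one such edge is left, and then it
is zero by (ii). Conversely, (ii) concerns only orientations with $T(o)$
not maximal.

If $T$ is maximal, then $T(o)=T$ exactly when all the edges at $T$ point
away from $T$. These orientations are connected by reversals of type (i),
and such reversals never change $T(o)$. So (i), (ii) and the pins say that
$f$ is a function of $T(o)$ which vanishes unless $T(o)$ is good.

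A reversal of type (iii) changes $T(o)$ by a slide between $v$ and $u$.
Every slide from a maximal $T$ arises in this way: orient the edges at $T$
away from $T$, and the remaining edges at $u$ away from $u$. Slides between
two sets which are not maximal impose no condition.
\end{proof}

\section{Tools from the convolution category}\label{sec:tools}

\subsection{Standard facts}
Let $\mathcal F$ be the variety of complete flags in $\C^n$, and let $D$
be the $GL_n$-equivariant derived category of $\mathcal F\times\mathcal F$.
We write convolution as a product, and normalize the perverse
$t$-structure so that the unit $\delta$ is perverse. The orbit indexed by
$x\in\mathfrak S_n$ has a standard object $\Delta_x$ and a costandard
object $\nabla_x$. Put $\tau_i=\Delta_{s_i}$, and let $L_i$ be its simple
quotient. The following facts can be found in \cite[Chapter~7]{Ac}.
\begin{enumerate}
\item[(D1)] If $\ell(xy)=\ell(x)+\ell(y)$, then
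$\Delta_x\Delta_y=\Delta_{xy}$ and $\nabla_x\nabla_y=\nabla_{xy}$. Also
$\Delta_x^{-1}=\nabla_{x^{-1}}$.
\item[(D2)] There are triangles $\delta\to\tau_i\to L_i$ and
$L_i\to\tau_i^{-1}\to\delta$, and $L_i\tau_i=\tau_iL_i=L_i[-1]$.
\item[(D3)] Convolution with $\Delta_x$ is left $t$-exact, and convolution
with $\nabla_x$ is right $t$-exact. So $\Delta_x\nabla_y$ is perverse.
\item[(D4)] If the orbit of $x$ misses the support of $Z$, then
$\Hom^\bullet(\Delta_x,Z)$ and $\Hom^\bullet(Z,\nabla_x)$ vanish.
\end{enumerate}

For a set $J$ of simple reflections, let $D_J$ be the triangulated
subcategory generated by the $\Delta_x$, or equivalently the $\nabla_x$,
with $x\in W_J$. It is the analogous category for a Levi subgroup.
Convolution of objects from different factors of this subgroup is their
external product.

Let $n$ be even and $O=\{s_1,s_3,\dots,s_{n-1}\}$. The perverse sheaves in
$D_O$ are the equivariant perverse sheaves on $(\mathbb P^1)^{n/2}$. By the
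usual quiver description (\cite{GGM}) they are the modules over
$R^{\otimes n/2}$, with one leg for each pair of coordinates. On the leg
of $s_i$, the objects $\delta,L_i,\tau_i,\tau_i^{-1}$ are
$\delta,L,\Delta,\nabla$. We denote the left and right adjoints of the
inclusion $D_O\subset D$ by $\iota^*$ and $\iota^!$. By (D2) there are
triangles $\tau_i^p\to\tau_i^{p+1}\to L_i[-p]$, whence
\begin{equation}\label{eq:power}
\tau_i^{2s-1}\in\pD^{\ge0},\qquad
\pH^0(\tau_i^{2s-1})=
\begin{cases}\nabla&(s=0),\\ \Delta&(s>0).\end{cases}
\end{equation}

\subsection{Deleting a crossing}

\begin{lemma}\label{lem:delete}
Let $X,Z,Z'\in D_J$ and $s_i\notin J$. Suppose that $\Hom^j(X,ZZ')=0$ for
$j<k$. Then $\Hom^j(X,Z\tau_iZ')\simeq\Hom^j(X,ZZ')$ for $j\le k$.
\end{lemma}

\begin{proof}
First, $\Hom^\bullet(X,Z\tau_i^{-1}Z')=0$. It suffices to check this for
standard $Z,Z'$. These are invertible in $D_J$, so they can be moved to the
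first argument, and (D4) applies. By (D2) it follows that
$\Hom^j(X,ZL_iZ')=\Hom^{j-1}(X,ZZ')$. Now use the triangle
$ZZ'\to Z\tau_iZ'\to ZL_iZ'$.
\end{proof}

\subsection{A formula of Mackey type}
Let $J,J'\supset O$. Let $w$ permute the pairs of coordinates, keeping the
order inside each pair. Assume that $w$ is the shortest element of
$W_JwW_{J'}$, and that $W_J\cap wW_{J'}w^{-1}=W_O$. By
\cite[Proposition~2.1.7]{GP},
\begin{equation}\label{eq:length}
\ell(xwy)=\ell(x)+\ell(w)+\ell(y)
\end{equation}
if $y\in W_{J'}$ and $x\in W_J$ is shortest in $xW_O$. By (D1), the
monoidal functor $\Phi(Z)=\Delta_w^{-1}Z\Delta_w$ permutes the $\tau_i$
with $i$ odd. So it is a $t$-exact autoequivalence of $D_O$, and it acts on
tensor products of elementary modules by permuting the legs.

\begin{lemma}\label{lem:mackey}
For $X\in D_J$ and $Y\in D_{J'}$,
\[
\Hom(X,\Delta_wY\Delta_w^{-1})\simeq\Hom(\Phi(\iota^*X),\iota^!Y).
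\]
\end{lemma}

\begin{proof}
The fibre of $X\to\iota^*X$ is built from the $\Delta_x$ with
$x\in W_J\setminus W_O$. For such $x$, the shortest element of $xwW_{J'}$
is longer than $w$, by \eqref{eq:length}. So $xw\not\le wy$ for all
$y\in W_{J'}$, and $\Hom^\bullet(\Delta_x\Delta_w,\Delta_wY)=0$ by (D4).
Thus we may replace $X$ by $\iota^*X$ on the left side, which then equals
$\Hom(\Phi(\iota^*X),Y)$. The lemma follows by adjunction.
\end{proof}

\section{The vertex modules and the edge modules}\label{sec:small}

\subsection{A vertex with $k$ legs}
Let $n=2k$. The element $t_j=s_{2j}s_{2j-1}s_{2j+1}s_{2j}$ exchanges the
$j$-th and $(j+1)$-st pairs. Put $c_k=t_1\cdots t_{k-1}$ and
$z_k=s_1s_3\cdots s_{2k-1}$. These expressions are reduced.

\begin{lemma}\label{lem:vertex}
The object $\iota^!(\Delta_{c_k}\nabla_{z_k})$ lies in $\pD^{\ge0}$, and
its $\pH^0$ is a star.
\end{lemma}

\begin{proof}
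The first assertion follows from (D3). Let $Z$ be an elementary module on
the $j$-th leg, and let $S$ be a set of $s$ other legs. Moving $P_S$ to the
second argument gives
\begin{equation}\label{eq:vertex}
\Hom^\bullet(ZP_S,\Delta_{c_k}\nabla_{z_k})
=\Hom^\bullet\Bigl(Z,\ \Delta_{c_k}\prod_{i=1}^k\tau_{2i-1}^{q_i}\Bigr).
\end{equation}
Here $q_j=-1$, $q_i=0$ for $i\in S$, and $q_i=-2$ otherwise.

We remove the pairs one at a time. Conjugation by $\Delta_{t_i}$ exchanges
$\tau_{2i-1}$ and $\tau_{2i+1}$. If $j<k$, move $\tau_{2k-1}^{q_k}$ to the
left of $\Delta_{t_{k-1}}$, where it becomes $\tau_{2k-3}^{q_k}$. Now
$\tau_{2k-1}$ occurs once, and we delete it. What remains of
$\Delta_{t_{k-1}}$ is
\[
\tau_{2k-2}\tau_{2k-3}\tau_{2k-2}=\tau_{2k-3}\tau_{2k-2}\tau_{2k-3}.
\]
We delete $\tau_{2k-2}$, which now occurs once. The result has the form
\eqref{eq:vertex} with $k-1$ pairs, and $\sum q_i$ has increased by two.

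If $j=k>1$, move $\tau_1^{q_1}$ to the left of $\Delta_{t_1}$ and delete
$\tau_1$ and then $\tau_2$ in the same way. This leaves $\tau_3^{q_1+2}$ on
the left, and it passes through $\Delta_{t_2\cdots t_{k-1}}$ to become
$\tau_{2k-1}^{q_1+2}$. Again $\sum q_i$ has increased by two.

At the end we reach $\Hom^\bullet(Z,\tau_{2j-1}^p)$, where
$p=\sum q_i+2(k-1)=2s-1$. This vanishes in negative degrees by
\eqref{eq:power}. So Lemma~\ref{lem:delete}, applied in the reverse order,
shows that no deletion changes the part of degree zero. By
\eqref{eq:slice} and \eqref{eq:power}, the slice is $\nabla$ for $s=0$ and
$\Delta$ for $s>0$.
\end{proof}

\subsection{An edge}
Let $n=4$ and $X_0=(\tau_1\tau_3\tau_2)^{-1}L_2\tau_2$.

\begin{lemma}\label{lem:edge}
The object $\iota^*X_0$ lies in $\pD^{\le0}$, and its $\pH^0$ is a star.
\end{lemma}

\begin{proof}
For $x\in W_O$ we have
$\Hom^\bullet(X_0,\nabla_x)=\Hom^\bullet(L_2,\Delta_{s_1s_3s_2}\nabla_{xs_2})$.
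This vanishes in negative degrees by (D3), which proves the first
assertion. Put $U=\pH^0(\iota^*X_0)$ and
$\Theta^j(Z)=\Hom^j(L_2[-1],Z)$. By (D2) and (D4),
\begin{equation}\label{eq:theta}
\Theta^j(Z)=\Hom^j(\delta,Z)\quad(Z\in D_{\{s_1\}}).
\end{equation}
Let $Z$ be an $R$-module on the first leg and let $q=\pm1$. Since
$\tau_3\tau_2\tau_3^q=\tau_2^q\tau_3\tau_2$,
\[
\Hom(U,Z\tau_3^q)=\Theta^0(\tau_1\tau_3\tau_2Z\tau_3^q)
=\Theta^0(\tau_1\tau_2^q\tau_3\tau_2Z).
\]
By Lemma~\ref{lem:delete} this is $\Theta^0(\tau_1\tau_2^{q+1}Z)$, provided
that the latter groups vanish in negative degrees. They do so in the three
cases that follow.

If $q=-1$, then \eqref{eq:theta} gives
$\Theta^\bullet(\tau_1Z)=\Hom^\bullet(\nabla,Z)$. So the slice of $U$ at
the first leg and $S=\emptyset$ is $\nabla$. By the symmetry between $s_1$
and $s_3$, the same holds for the second leg.

Let $q=1$ and $Z=\delta$. By (D2) and \eqref{eq:theta},
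$\Theta^j(\tau_2^2)=\Hom^{j-2}(\delta,\delta)$. Deleting $\tau_1$ therefore
gives
\begin{equation}\label{eq:vanish}
\Theta^j(\tau_1\tau_2^2)=\Theta^j(\tau_2\tau_1\tau_2)=0\qquad(j\le1).
\end{equation}
In particular $\Hom(U,\delta\boxtimes\Delta)=0$.

Let $q=1$ and $Z=\tau_1$. There are triangles
\[
\tau_1\tau_2\tau_1\to\tau_1\tau_2^2\tau_1\to\tau_1L_2\tau_1[-1],\qquad
\tau_1L_2\tau_1[-1]\to\tau_1^2\to\tau_1\tau_2\tau_1 .
\]
With \eqref{eq:vanish} and \eqref{eq:theta} they give, for $j\le0$,
\[
\Theta^j(\tau_1\tau_2^2\tau_1)=\Theta^j(\tau_1^2)=\Hom^j(\nabla,\Delta).
\]
So $\Hom(U,\Delta\boxtimes\Delta)$ has dimension one.

Thus all four spaces $U_S$ have dimension one. The remaining slice at the
first leg has no quotient $\delta$, so it is $\Delta$. The second leg is
symmetric.
\end{proof}

\section{Determination of the multiplicities}\label{sec:mult}

We state the formula first.

\begin{theorem}\label{thm:formula}
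Let $(\Gamma,F)$ be as in Section~\ref{sec:graph}, with $e$ edges, and put
$n=4e+2|F|$. For each of the groups $GL(n,\C)$, $U(n,n)$, $SL(2n,\R)$ and
$Sp(2n,\R)$, one can write down $Q$ and $w$ in polynomial time so that
\[
\dim\Hom_{\lie g,K}(V(Q),I_w)=\dim\mathcal S_\kappa(\Gamma,F)
\]
for some $\kappa$. The module $V(Q)$ is unitary. For $U(n,n)$ and
$Sp(2n,\R)$ it is a discrete series module.
\end{theorem}

For example, let $\Gamma$ be a disjoint union of $m$ cycles of length four,
with no pins. It has $2^m$ maximal independent sets, and none of them
admits a slide. So a discrete series of $Sp(32m,\R)$ occurs $2^m$ times in
the socle of a principal series.

\subsection{Proof for $GL(n,\C)$}
Order the vertices, and order the set of edges and pins. List the legs
lexicographically in two ways: first by edge or pin and then by vertex, or
first by vertex and then by edge or pin. Give each leg two consecutive
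coordinates. The first list defines $J$, with a block of size four for
each edge and of size two for each pin. The second defines $J'$, with a
block of size $2k$ for each vertex with $k$ legs.

Let $w_1$ carry the second list to the first. It is increasing on the
blocks of $J'$, and its inverse is increasing on the blocks of $J$. An edge
or a pin shares at most one leg with a given vertex. So $w_1$ satisfies the
assumptions made before Lemma~\ref{lem:mackey}.

Let $c$ and $z$ be the products of the $c_k$ and of the $z_k$ over the
vertex blocks. Let $\alpha$ and $\beta$ be the products of $s_1s_3s_2$ and
of $s_2$ over the edge blocks, in local coordinates. Let $\mathcal L$ be
the product of $L_2$ over the edge blocks and $L_1$ over the pin blocks.
Put $u=\alpha w_1c$ and $v=zw_1^{-1}\beta$. By \eqref{eq:length}, applied
to $u$ and $v^{-1}$,
\[
\Delta_u\nabla_v=\Delta_\alpha\,\Delta_{w_1}(\Delta_c\nabla_z)
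\Delta_{w_1}^{-1}\,\nabla_\beta .
\]
Apply Lemma~\ref{lem:mackey} with
$X=\Delta_\alpha^{-1}\mathcal L\Delta_\beta$ and $Y=\Delta_c\nabla_z$. Both
are external products over the blocks. By Lemmas~\ref{lem:vertex} and
\ref{lem:edge}, $\Phi(\iota^*X)\in\pD^{\le0}$ and $\iota^!Y\in\pD^{\ge0}$,
and their $\pH^0$ satisfy the hypotheses of Proposition~\ref{prop:slide}.
Hence
\begin{equation}\label{eq:main}
\Hom(\mathcal L,\Delta_u\nabla_v)\simeq\mathcal S_\kappa(\Gamma,F).
\end{equation}

Let $(n_1,\dots,n_r)$ be the composition of $n$ with parts $1,2,1$ for each
edge and $2$ for each pin. Then $\mathcal L$ is the shifted constant sheaf
on the variety of pairs of flags $(A_\bullet,B_\bullet)$ such that
\begin{equation}\label{eq:support}
A_d=B_d\qquad\text{for }d=n_1+\dots+n_i,\quad 1\le i\le r.
\end{equation}Let $w_0$ be the longest element of $\mathfrak S_n$. Since
$\nabla_v=\nabla_{w_0}\Delta_{w_0v}$, the left side of \eqref{eq:main} is
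$\Hom(\nabla_{u^{-1}}\mathcal L\nabla_{v^{-1}w_0},\nabla_{w_0})$. The first
argument lies in $\pD^{\le0}$. So this space is dual to the stalk of its
$\pH^0$ at a pair of opposite flags $(E,E')$. That stalk is
$H^{\dim\mathcal Z}(\mathcal Z)$, where $\mathcal Z$ consists of the pairs
\eqref{eq:support} with $(E,A_\bullet)$ in relative position $u^{-1}$ and
$(B_\bullet,E')$ in relative position $v^{-1}w_0$. Thus
\begin{equation}\label{eq:Z}
H^{\dim\mathcal Z}(\mathcal Z)^*\simeq\mathcal S_\kappa(\Gamma,F).
\end{equation}

For $G=GL(n,\C)$ we have $\mathcal B=\mathcal F\times\mathcal F$, with base
point $(E,E')$ and $K_\C=GL_n$ acting diagonally. Let $Q$ be the variety
\eqref{eq:support}. Then $\mathcal Z=Q\cap C_w$ for an explicit $w$. The
group $M_m$ is connected, so it acts trivially on cohomology, and
Proposition~\ref{prop:cells} finishes the proof.

\subsection{Proof for $SL(2n,\R)$}
Give $\C^{2n}$ the quadratic form for which the standard basis is
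orthonormal. The base point is the coordinate flag $E_\bullet$. If
$F_\bullet$ is a flag with $F_n$ isotropic, then the spaces $F_k$ and
$F_{2n-k}^\perp$, for $k\le n$, are two complete flags in $F_n$. Let $Q'$
be the set of such $F_\bullet$ for which these two flags satisfy
\eqref{eq:support}.

Consider the Bruhat cells on which $\dim(F_n\cap E_k)=\lfloor k/2\rfloor$
for all $k$. An isotropic $F_n$ with this property contains an isotropic
line $l_1\subset E_2$, and so lies in $l_1\oplus E_2^\perp$. By induction
$F_n=l_1\oplus\dots\oplus l_n$, where $l_j$ is one of the two isotropic
lines in the $j$-th coordinate plane. The flag $E_\bullet$ induces on $F_n$
the flag of the spaces $l_1+\dots+l_k$. Through
$\C^{2n}/F_n\simeq F_n^*$ it also induces the opposite flag, of the spaces
$l_{k+1}+\dots+l_n$. The cells in question are distinguished by the
positions of our two flags relative to these. So there is an explicit $w'$
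for which $Q'\cap C_{w'}$ is a disjoint union of $2^n$ copies of
$\mathcal Z$.

The group $\{\pm1\}^{2n}$ permutes the copies transitively. The stabilizer
of a copy acts on it through the diagonal torus of $GL(F_n)$, hence
trivially on its cohomology. Let $Q$ be one of the two components of $Q'$.
It contains half of the copies, and $M_m$ is transitive on these. So
$H^{\dim\mathcal Z}(Q\cap C_{w'})^{M_m}=H^{\dim\mathcal Z}(\mathcal Z)$, and
we conclude by \eqref{eq:Z} and Proposition~\ref{prop:cells}.

\subsection{Proof for $U(n,n)$ and $Sp(2n,\R)$}
Consider the word with $n_1$ letters $\mathsf A$, then $n_1$ letters
$\mathsf B$, then $n_2$ letters $\mathsf A$, then $n_2$ letters
$\mathsf B$, and so on. Let $a(k)$ and $b(k)$ count the two kinds among its
first $k$ letters. We consider flags of the form
\begin{equation}\label{eq:split}
F_k=A_{a(k)}\oplus B_{b(k)}\qquad(k\le2n).
\end{equation}
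Below, $E$ is the subspace fixed by a Siegel parabolic subgroup $P$
containing the base Borel subgroup. Each $P$-orbit in $\mathcal B$ maps to
the flag variety of the Levi factor, and its Bruhat cells are the inverse
images of the Bruhat cells there.

For $U(n,n)$, the group $K_\C=GL_n\times GL_n$ acts on $\C^n\oplus\C^n$,
and $E$ is the diagonal. The base point induces opposite flags on
$E\simeq\C^n$ and on $(\C^n\oplus\C^n)/E\simeq\C^n$. The flags
\eqref{eq:split} form a closed orbit $Q$, and
$F_k\cap E\simeq A_{a(k)}\cap B_{b(k)}$. So such a flag lies in the
$P$-orbit
\begin{equation}\label{eq:orbit}
\dim(F_k\cap E)=b(k)\qquad(k\le2n)
\end{equation}
if and only if $B_{b(k)}\subset A_{a(k)}$ for all $k$. This is equivalent
to \eqref{eq:support}. The flags induced on $E$ and on the quotient are
then $B_\bullet$ and $A_\bullet$. Hence $Q\cap C_w\simeq\mathcal Z$ for an
explicit $w$, and $M_m$ is connected.

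For $Sp(2n,\R)$, the group $K_\C=GL_{2n}$ acts on
$\C^{2n}\oplus(\C^{2n})^*$. Identify the two summands by the quadratic form
above, and let $E$ be the diagonal. The flags \eqref{eq:split} with
$A_n\perp B_n$ form a closed orbit $Q$ of isotropic flags. As before,
\eqref{eq:orbit} is equivalent to \eqref{eq:support}; in particular
$A_n=B_n$ is isotropic. The spaces $F_k\cap E$ and $F_k^\perp\cap E$ then
form the flag
\[
B_1\subset\dots\subset B_n=A_n^\perp\subset\dots\subset A_1^\perp
\]
in $E$. So the intersection of $Q$ with the orbit \eqref{eq:orbit} maps
isomorphically onto $Q'$. Hence $Q\cap C_w\simeq Q'\cap C_{w'}$ for an
explicit $w$, compatibly with $M_m=\{\pm1\}^{2n}$.

In both cases the invariant top cohomology is
$H^{\dim\mathcal Z}(\mathcal Z)$. This completes the proof of
Theorem~\ref{thm:formula}.

\section{Determination of the complexity. Principal series case}
\label{sec:hard}

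The input of the problem is the pair $(Q,w)$, given by a composition of $n$
and an element of the Weyl group.

\begin{theorem}\label{thm:hard}
For each of the four families of groups, it is $\PSPACE$-hard to decide
whether $V(Q)$ lies in the socle of $I_w$. For $U(n,n)$ and $Sp(2n,\R)$
this holds with $V(Q)$ a discrete series module. It holds even if the
multiplicity in the socle is known to be at most one.
\end{theorem}

It follows at once from Theorem~\ref{thm:formula} and the next
proposition.

\begin{proposition}\label{prop:reduction}
Fix a language in $\PSPACE$. From an input word one can construct
$(\Gamma,F)$ in polynomial time so that, for every $\kappa$, the space
$\mathcal S_\kappa(\Gamma,F)$ has dimension one if the word is in the
language, and zero otherwise.
\end{proposition}

\subsection{Systems of rules}
A \emph{context} is an assignment of values to some of the bits
$x_1,\dots,x_m$. A \emph{rule} is a pair $(i,C)$, where the context $C$
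does not involve $x_i$. It allows $x_i$ to be flipped in any
$x\in\{0,1\}^m$ which matches $C$. A \emph{system} consists of a list of
rules, such that no $x$ matches two rules with the same $i$, and a list of
\emph{fatal} contexts. The allowed flips are the edges of a graph
$\mathcal G$ on $\{0,1\}^m$. A vertex of $\mathcal G$ is fatal if it
matches a fatal context.

\begin{lemma}\label{lem:rules}
Suppose that $\mathcal G$ is a forest. One can construct $(\Gamma,F)$ in
polynomial time so that, for every $\kappa$,
$\dim\mathcal S_\kappa(\Gamma,F)$ is the number of components of
$\mathcal G$ with no fatal vertex.
\end{lemma}

\begin{proof}
For each $i$ take two cliques
\[
\mathcal A_i=\{0_i,1_i\}\cup\{\text{rules for }i\},\qquad
\mathcal A'_i=\{0'_i,1'_i\},
\]
and add the edges $0_i1_i'$ and $1_i0_i'$. If the context of a rule gives
$x_j$ the value $\varepsilon$, join that rule to all of $\mathcal A_j$
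except $\varepsilon_j$. Now let $N$ run through the sets $\mathcal A_i$,
the sets $\mathcal A'_i$, and, for each fatal context, the set of the
vertices $\varepsilon'_j$ which contradict it. For each $N$ add a vertex
$g_N$ joined to all of $N$, and a pinned leaf $p_N$ joined to $g_N$.

Let $T$ belong to a stable component. It contains every $p_N$, hence no
$g_N$. It meets every $N$, since otherwise the token on $p_N$ could slide
to $g_N$. So $T$ consists of $F$ and one vertex of each $\mathcal A_i$ and
each $\mathcal A'_i$. Call such an independent set \emph{full}, and let
$x(T)\in\{0,1\}^m$ be given by its tokens in the $\mathcal A'_i$. Full sets
are good. A slide from a full set either stays inside one of these cliques,
or moves some $p_N$. The second kind exists exactly when $x(T)$ is fatal.

If a full set $T$ contains a rule, then $x(T)$ matches its context. If it
contained two rules, then neither context would involve the bit of the
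other rule. The two flips would then span a cycle of length four in
$\mathcal G$. So the full sets are the sets $T_x$, with no rule, and the
sets $T_{x,\mathsf r}$, with one rule $\mathsf r$ matched by $x$.

A token cannot slide between $0_i$ and $1_i$, because of the token in
$\mathcal A_i'$. It cannot slide between two rules for $i$, because their
contexts are incompatible. The token in $\mathcal A_i'$ can move exactly
when $T$ contains a rule for $i$. So the slides between full sets are
\[
T_x\leftrightarrow T_{x,\mathsf r}\leftrightarrow T_{x',\mathsf r}
\leftrightarrow T_{x'},
\]
where $\mathsf r$ flips $x$ to $x'$. They form a subdivision of
$\mathcal G$. The stable components are therefore trees, and correspond to
the components of $\mathcal G$ with no fatal vertex.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:reduction}}
Take a polynomial space machine for the complement of the language, with a
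unique accepting configuration which is fixed by its transition map. From
the input word we obtain, in polynomial time, a Boolean circuit $\phi$,
strings $y,y'$ and an integer $k$ of polynomial size, such that the word is
in the language if and only if $\phi^{2^k}(y)\neq y'$.

Take a register consisting of data bits, a counter with $k$ bits, a bit
$\eta$, and scratch bits. Write a straight-line program whose instructions
have the form $x_i:=g(x_j,x_{j'})$ with $i\ne j,j'$. One pass applies
$\phi$ to the data, adds one to the counter modulo $2^k$, stores the carry
in $\eta$, and clears the scratch bits. It does so whatever the old values
of $\eta$ and of the scratch bits are. Pad the program to $2^l-1$
instructions with $l\ge2$, numbered from $0$. Add $l$ control bits, which
store $p\in\{0,\dots,2^l-1\}$ in a cyclic Gray code. We allow three kinds
of flips.
\begin{enumerate}
\item If $p<2^l-1$, the target bit of instruction $p$ may be flipped.
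\item The control may pass between $p$ and $p+1$ if the equation of
instruction $p$ holds.
\item The control may pass between $2^l-1$ and $0$ if $\eta=0$.
\end{enumerate}
These flips are given by polynomially many rules. Each context specifies
all the control bits which are not being flipped, and for (2) also the bits
of the instruction. So the rules for one bit have incompatible contexts.

Direct the edges of kind (1) towards the state where the equation holds,
and the others in the direction of execution. Every vertex then has exactly
one outgoing edge, except the \emph{terminal} ones, with $p=2^l-1$ and
$\eta=1$, which have none. Following the edges runs the program. From any
vertex this ends, because each complete pass advances the counter. So
$\mathcal G$ is a forest, with one terminal vertex in each component.

Let $s$ be the vertex with data $y$ and all other bits, and $p$, equal to
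zero. Let $t$ be the terminal vertex with data $y'$ and with counter and
scratch bits zero. Then $s$ is connected to $t$ if and only if
$\phi^{2^k}(y)=y'$. Declare $s$ to be fatal, and also every terminal vertex
other than $t$; the latter takes one context for each register bit other
than $\eta$. Only the component of $t$ can be free of fatal vertices, and
it is so exactly when it does not contain $s$. Now apply
Lemma~\ref{lem:rules}. \qed

\subsection{Formulas of Kazhdan--Lusztig type}
A function is in $\mathrm{GapP}$ if it counts, with signs, the words of
polynomial length which pass a polynomial time test (\cite{FFK}). By a
\emph{counting formula} we mean a fixed expression built from such
functions by comparisons, by products of polynomially many factors, and by
sums, maxima and minima over words of polynomial length. Its value can be
computed in polynomial time with an oracle in the counting hierarchy
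$\mathrm{CH}\subset\PSPACE$ (\cite{W}).

The coefficients of the Kazhdan--Lusztig polynomials of $\mathfrak S_n$ are
in $\mathrm{GapP}$. Indeed, for $2k<\ell(y)-\ell(x)$, the defining identity
in \cite{KL} reads
\[
[q^k]P_{x,y}=-\sum_{x<x'\le y}\ \sum_i\,[q^i]R_{x,x'}\cdot[q^{k-i}]P_{x',y}.
\]
For $ys<y$, the polynomial $R_{x,y}$ is $R_{xs,ys}$ or
$(q-1)R_{x,ys}+qR_{xs,ys}$, according as $xs<x$ or not. Both recursions
have depth at most $\binom n2$, and expanding them gives a signed count. In
particular the composition factors of the modules $I_w$ of $GL(n,\C)$ are
given by a counting formula. Theorem~\ref{thm:hard} now yields the
contrast.

\begin{corollary}\label{cor:noformula}
Unless $\mathrm{CH}=\PSPACE$, there is no counting formula for the first
floor of the socle filtration, in any of the four families. In particular
there is no such formula in terms of the coefficients of the
Kazhdan--Lusztig polynomials of the symmetric groups.
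\end{corollary}

\section{Determination of the complexity. Khovanov homology case}
\label{sec:Kh}

Let $Kh^{i,j}$ denote Khovanov homology with coefficients in a field of
characteristic zero, which we may take to be $\C$.

\begin{theorem}\label{thm:Kh}
From $(\Gamma,F)$ one can construct in polynomial time a link diagram and
an integer $k$ such that
$\bigoplus_{i-j=k}Kh^{i,j}\simeq\mathcal S_\kappa(\Gamma,F)$ for some
$\kappa$. It is $\PSPACE$-complete to decide, for a given link diagram and
integer $k$, whether $\bigoplus_{i-j=k}Kh^{i,j}\ne0$.
\end{theorem}

The hardness follows from the first assertion and
Proposition~\ref{prop:reduction}. The differentials of the Khovanov complex
are integer matrices of exponential size with easily computed entries, and
rank can be computed in polylogarithmic space (\cite{IMR}). So the problem
is in $\PSPACE$. It remains to prove the first assertion.

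\subsection{Complexes of tangles}
We use Bar-Natan's homotopy category $\mathcal K$ of complexes of
crossingless matchings of $2m$ points (\cite{BN1}, \cite{BN2}). If two
matchings glue to $c$ circles, the morphisms between them form
$(\C[x]/x^2)^{\otimes c}$, with lowest degree $m-c$ and $\deg x=2$.

We combine the homological and the quantum degree of a term into its
\emph{diagonal degree} $d$, so that a component of the differential of
degree $k$ goes from $d$ to $d+1-k$. We ignore the shift which preserves
$d$, and sum all spaces of maps over it. Every complex is equivalent to a
minimal one, in which all components have $k\ge1$. Truncation of minimal
complexes by $d$ defines a $t$-structure, whose simple objects are the
matchings. Its heart consists of the \emph{linear} complexes, with $d=0$
throughout. We again write $\pH^j$ for its cohomology.

Let $[T]$ be the complex of a tangle diagram $T$, with every resolution
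placed at $d=0$. A circle splits into two summands with $d=\pm1$. The
complex is invariant under the second and third Reidemeister moves, and a
kink shifts it by $[\pm1]$. If $\bar T$ is the reflection of $T$, then
\begin{equation}\label{eq:pair}
\Hom^j([T],[T'])=H^{j-m}[\bar T\,T'].
\end{equation}
For a link diagram of writhe $\omega$, the group $H^d$ is
$\bigoplus_{i-j=d-\omega}Kh^{i,j}$. Changing all crossings induces a
duality on $\mathcal K$, which reverses $d$ and fixes the matchings.

Let $\tau_i$ add a crossing at the boundary points $i,i+1$. We choose its
handedness so that $a\tau_i=a[-1]$ if the matching $a$ joins these points.
For any other matching, $a\tau_i$ is linear. So $\tau_i$ is left $t$-exact,
and dually $\tau_i^{-1}$ is right $t$-exact.

Divide the boundary into \emph{feet} of four consecutive points, indexed by
$H$. A matching is \emph{internal} if every arc stays in one foot, and a
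complex is internal if its minimal form consists of internal matchings. One
foot has two matchings, the identity $\delta$ of two strands and the
cup-cap $L$. They are connected by two saddles $a,b$, and the composites
$ab$ and $ba$ are nonzero. The composites for different feet are linearly
independent. So a linear internal complex is the same as a graded space
with operators $a_h,b_h$, such that $a_hb_h=b_ha_h=0$ and operators for
different feet anticommute. Multiply $a_h$ and $b_h$ by
$(-1)^{\#\{h'\in S\,:\,h'<h\}}$. We see that linear internal complexes are
graded $R^{\otimes H}$-modules. The two crossings of two strands are
$\Delta$ and $\nabla$. Formula \eqref{eq:power} holds for them with the
same proof.

\subsection{Twists as projectors}
Let $\Omega_h$ add the inverse half twist on the four strands of the foot
$h$, followed by the shift $[-2]$. Put $\Omega=\prod_h\Omega_h$. The half
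twist gives each of the two arcs of $\delta$ or $L$ one kink. So $\Omega$
fixes every internal matching. It is thus $t$-exact on internal complexes,
and fixes the tensor products of elementary modules.

\begin{lemma}\label{lem:twist}
Let $Z\in\mathcal K^{>-r}$, with $r\geq0$. Suppose that $\Hom^j(a,Z)=0$ for
$j<0$ and all internal matchings $a$. Then $Z\Omega^r\in\mathcal K^{\ge0}$,
and $Y=\pH^0(Z\Omega^r)$ is internal. Moreover $\Hom(X,Y)\simeq\Hom(X,Z)$
for every tensor product $X$ of elementary modules.
\end{lemma}

\begin{proof}
We first show that the half twist is linear, as a tangle with eight ends.
It is built by adding four arcs in turn, each running along the boundary
above the earlier ones. To add an arc, insert a short cup, which is a
$t$-exact operation, and drag one of its ends over the points in between.
Dragging the right end to the right uses crossings of one handedness.
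Dragging the left end to the left uses the other, and gives the same
diagram. So the complex lies both in $\mathcal K^{\ge0}$ and in
$\mathcal K^{\le0}$.

Hence $\Omega_h$ is given by a complex of crossingless tangles on four
strands, all with $d=2$. Attaching such a tangle to a matching creates at
most two circles. It creates two only if the tangle has no through strand,
and then the result is internal at $h$. So $\Omega_h$ is left $t$-exact,
and for $X\in\mathcal K^{\ge j}$ the object $\pH^j(X\Omega_h)$ is internal
at $h$. The $\Omega_h$ commute, so $\pH^j(X\Omega)$ is internal.

Suppose now that $X$ has internal cohomology in degrees less than $j$. By
the truncation triangle, $X\Omega$ has internal cohomology in degrees at
most $j$. So $Z\Omega^r$ has internal cohomology in degrees at most zero.
If its lowest cohomology were in a negative degree $j$, there would be an
internal matching $a$ with $\Hom^j(a,Z\Omega^r)\ne0$. This is impossible,
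since $a\Omega^{-r}=a$. The last assertion follows from
$X\Omega^{-r}\simeq X$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Kh}}
Draw the closure of a two-strand braid with $k$ empty boxes along it. Put a
crossing $\Delta$ in each of $k-1$ gaps between consecutive boxes, and
$\nabla$ in the last gap. Remove the boxes, and cut from each of them to
the outer region. What is left is a diagram in a disc with $k$ feet. Let
$N_k$ be its complex, shifted by $[2k-2]$. By \eqref{eq:pair}, for
elementary modules $X_i$, suitably numbered,
\begin{equation}\label{eq:necklace}
\Hom^\bullet(X_1\boxtimes\dots\boxtimes X_k,N_k)
=\Hom^\bullet(X_1\nabla X_2\nabla\cdots\nabla X_k,\nabla),
\end{equation}
where the products on the right are those of two-strand tangles.

If the $X_i$ are simple, the first argument on the right lies in
$\mathcal K^{\le0}$, because $L\nabla=L[1]$ and $LL=L[1]\oplus L[-1]$. So
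\eqref{eq:necklace} vanishes in negative degrees. If one factor is $X$, and
the others are $s$ copies of $\nabla$ and some copies of $\Delta$, then the
right side is $\Hom^\bullet(X,\tau^{2s-1})$. By \eqref{eq:slice} and
\eqref{eq:power}, this is the condition which defines a star.

Place the complexes $N_k$ for the vertices of $\Gamma$ side by side. Move
their feet, as cables of four parallel strands, into the order given by the
edges and pins. Call the result $Z_V$. A small tangle attached to a foot
can be pulled along its cable by the second and third Reidemeister moves.
So maps to $Z_V$ from tensor products of elementary modules are computed
vertex by vertex, by \eqref{eq:necklace}. We have $Z_V\in\mathcal K^{>-r}$
for an $r$ of polynomial size, since each crossing lowers $d$ by at most
one. By Lemma~\ref{lem:twist}, $Z_V\Omega^r$ lies in $\mathcal K^{\ge0}$,
and its $\pH^0$ is a $\Pi_V$-module.

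For the edges, note that $\tau_1\tau_2\tau_3[1]$ rotates a foot by a
quarter turn. It exchanges $\delta$ with $L$, and hence $\Delta$ with
$\nabla$. Apply it to one foot of $N_2$. Let $Z_E$ consist of one copy of
this complex for each edge and of the matching $L$ for each pin, side by
side. Enlarge $r$ so that $Z_E\in\mathcal K^{>-r}$ too. By
Lemma~\ref{lem:twist}, $Z_E\Omega^r\in\mathcal K^{\ge0}$. Its $\pH^0$ is
$L$ on the pin legs. On the other legs it has the slices of a
$\Pi_E$-module with $\Delta$ and $\nabla$ interchanged. The duality
interchanges them again. So the dual $Z_E'$ of $Z_E\Omega^r$ lies in
$\mathcal K^{\le0}$, and its $\pH^0$ is a module $X$ as in
Proposition~\ref{prop:slide}. Therefore
\[
\Hom(Z_E',Z_V\Omega^r)=\Hom\bigl(\pH^0Z_E',\,\pH^0(Z_V\Omega^r)\bigr)
\simeq\mathcal S_\kappa(\Gamma,F).
\]
Both arguments are explicit shifts of the complexes of explicit tangle
diagrams of polynomial size. By \eqref{eq:pair}, the left side is one
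diagonal of the Khovanov homology of the link obtained by gluing them.
\qed

\begin{thebibliography}{99}

\bibitem{A} N. Abe, \emph{On the existence of homomorphisms between
principal series of complex semisimple Lie groups}, arXiv:0712.2122.

\bibitem{Ac} P. Achar, \emph{Perverse sheaves and applications to
representation theory}, Amer. Math. Soc., 2021.

\bibitem{BN1} D. Bar-Natan, \emph{Khovanov's homology for tangles and
cobordisms}, Geom. Topol. \textbf{9} (2005).

\bibitem{BN2} D. Bar-Natan, \emph{Fast Khovanov homology computations},
J. Knot Theory Ramifications \textbf{16} (2007).

\bibitem{BB83} A. Beilinson and J. Bernstein, \emph{A generalization of
Casselman's submodule theorem}, Progr. Math. \textbf{40} (1983).

\bibitem{BB93} A. Beilinson and J. Bernstein, \emph{A proof of Jantzen
conjectures}, Adv. Soviet Math. \textbf{16} (1993).

\bibitem{CC} L. Casian and D. Collingwood, \emph{Weight filtrations for
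induced representations of real reductive Lie groups}, Adv. Math.
\textbf{73} (1989).

\bibitem{C} D. Collingwood, \emph{Embeddings of Harish-Chandra modules,
$\lie n$-homology and the composition series problem: the case of real rank
one}, Trans. Amer. Math. Soc. \textbf{285} (1984).

\bibitem{CK} M. Crichigno and T. Kohler, \emph{Clique homology is
$\mathrm{QMA}_1$-hard}, Nat. Commun. \textbf{15} (2024).

\bibitem{FFK} S. Fenner, L. Fortnow and S. Kurtz, \emph{Gap-definable
counting classes}, J. Comput. System Sci. \textbf{48} (1994).

\bibitem{GGM} A. Galligo, M. Granger and P. Maisonobe,
\emph{$\mathcal D$-modules et faisceaux pervers dont le support singulier
est un croisement normal}, Ann. Inst. Fourier \textbf{35} (1985).

\bibitem{GP} M. Geck and G. Pfeiffer, \emph{Characters of finite Coxeter
groups and Iwahori--Hecke algebras}, Oxford Univ. Press, 2000.

\bibitem{HTY} N. Hashimoto, K. Taniguchi and G. Yamanaka, \emph{The socle
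filtrations of principal series representations of $SL(3,\R)$ and
$Sp(2,\R)$}, arXiv:1702.05836.

\bibitem{HD} R. Hearn and E. Demaine, \emph{PSPACE-completeness of
sliding-block puzzles and other problems through the nondeterministic
constraint logic model of computation}, Theoret. Comput. Sci. \textbf{343}
(2005).

\bibitem{HMSW} H. Hecht, D. Mili\v ci\'c, W. Schmid and J. Wolf,
\emph{Localization and standard modules for real semisimple Lie groups I},
Invent. Math. \textbf{90} (1987).

\bibitem{HS} H. Hecht and W. Schmid, \emph{Characters, asymptotics and
$\lie n$-homology of Harish-Chandra modules}, Acta Math. \textbf{151}
(1983).

\bibitem{IMR} O. Ibarra, S. Moran and L. Rosier, \emph{A note on the
parallel complexity of computing the rank of order $n$ matrices}, Inform.
Process. Lett. \textbf{11} (1980).

\bibitem{JVW} F. Jaeger, D. Vertigan and D. Welsh, \emph{On the
computational complexity of the Jones and Tutte polynomials}, Math. Proc.
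Cambridge Philos. Soc. \textbf{108} (1990).

\bibitem{KL} D. Kazhdan and G. Lusztig, \emph{Representations of Coxeter
groups and Hecke algebras}, Invent. Math. \textbf{53} (1979).

\bibitem{KS} T. Kelom\"aki and D. Sch\"utz, \emph{On computational
complexity of Khovanov homology}, arXiv:2601.02119.

\bibitem{Kh} M. Khovanov, \emph{A categorification of the Jones
polynomial}, Duke Math. J. \textbf{101} (2000).

\bibitem{Kh2} M. Khovanov, \emph{Triply-graded link homology and Hochschild
homology of Soergel bimodules}, Internat. J. Math. \textbf{18} (2007).

\bibitem{KW} A. Knapp and N. Wallach, \emph{Szeg\"o kernels associated with
discrete series}, Invent. Math. \textbf{34} (1976).

\bibitem{KMM} H. Ko, V. Mazorchuk and R. Mr\dj en, \emph{Join operation for
the Bruhat order and Verma modules}, arXiv:2109.01067.

\bibitem{MO} T. Matsuki and T. Oshima, \emph{Embeddings of discrete series
into principal series}, Progr. Math. \textbf{82} (1990).

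\bibitem{Ng} L. Ng, \emph{A Legendrian Thurston--Bennequin bound from
Khovanov homology}, Algebr. Geom. Topol. \textbf{5} (2005).

\bibitem{Ro} L. Rozansky, \emph{A categorification of the stable $SU(2)$
Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$},
arXiv:1011.1958.

\bibitem{Ru} D. Rudolph, \emph{Towards a universal gateset for
$\mathrm{QMA}_1$}, arXiv:2411.02681.

\bibitem{SRZLL} A. Schmidhuber, M. Reilly, P. Zanardi, S. Lloyd and
A. Lauda, \emph{A quantum algorithm for Khovanov homology},
arXiv:2501.12378.

\bibitem{V} D. Vogan, \emph{Irreducible characters of semisimple Lie groups
III}, Invent. Math. \textbf{71} (1983).

\bibitem{VU} D. Vogan, \emph{Unitarizability of certain series of
representations}, Ann. of Math. \textbf{120} (1984).

\bibitem{W} K. Wagner, \emph{The complexity of combinatorial problems with
succinct input representation}, Acta Inform. \textbf{23} (1986).

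\bibitem{WW} B. Webster and G. Williamson, \emph{A geometric construction
of colored HOMFLYPT homology}, Geom. Topol. \textbf{21} (2017).

\bibitem{Y} H. Yamashita, \emph{Embeddings of discrete series into induced
representations of semisimple Lie groups I}, Japan. J. Math. \textbf{16}
(1990).

\end{thebibliography}

\end{document}
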